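\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\title{Existence of nonconstant self-similar profiles\\ of the focusing wave equation for all supercritical powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
We prove that the equation $u_{tt}-\Delta u=|u|^{p-1}u$ has a nonconstant radial self-similar profile, smooth across the light cone, in every dimension $d\ge3$ and for every energy-supercritical power $p$. This was known for $p\le1+4/(d-3)$ and, through explicit formulas, for $p=2$ and $p=3$. Below the Joseph--Lundgren exponent we obtain infinitely many profiles, confirming a prediction of Kycia and of Dai and Duyckaerts. At and above this exponent the oscillations that produce these profiles disappear, and we show that, apart from finitely many powers in each dimension, the number of profiles is finite. Nevertheless, a nonconstant profile always exists. We find it as the last solution whose Taylor coefficients, in suitable hodograph variables, are all positive.
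\end{abstract}

\section{Introduction}

A scale-invariant wave equation can lose regularity in a particularly simple way: a solution keeps its shape while it contracts to a point. In energy-supercritical problems such self-similar solutions are observed numerically both in generic blowup and on the threshold between blowup and dispersion \cite{BCT,GMS}. A theory of these phenomena has to begin by deciding which self-similar solutions exist.

We study this question for the radial focusing wave equation
\begin{equation}\label{wave}
u_{tt}=u_{rr}+\frac{d-1}{r}u_r+|u|^{p-1}u,\qquad d\ge3,\quad p>\frac{d+2}{d-2}.
\end{equation}
We shall use the positive constants
\[
\alpha=\frac2{p-1},\qquad \beta=d-2-2\alpha,\qquad \gamma=\alpha+\beta,\qquad \rho=\frac{\beta+1}2 .
\]
The function $u=(T-t)^{-\alpha}U(y)$, where $y=r/(T-t)$, solves \eqref{wave} if
\begin{equation}\label{profile}
(1-y^2)U''+\Bigl(\frac{d-1}{y}-2(\alpha+1)y\Bigr)U'-\alpha(\alpha+1)U+|U|^{p-1}U=0 .
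\end{equation}
By a \emph{profile} we mean a nonzero solution in $C^\infty[0,1]$, and we identify $U$ with $-U$. A profile gives a solution of \eqref{wave} that is smooth in the solid past light cone of $(T,0)$ and blows up at the vertex. Equation \eqref{profile} always has the constant solution $a_0$, which describes ODE blowup, and the singular solution $U_\infty$:
\[
a_0=\bigl(\alpha(\alpha+1)\bigr)^{\alpha/2},\qquad U_\infty(y)=(\alpha\gamma)^{\alpha/2}y^{-\alpha}.
\]

Every profile belongs to the shooting family
\begin{equation}\label{origin}
U(y;a)=a+\frac{\alpha(\alpha+1)a-a^p}{2d}\,y^2+O(y^4),\qquad a>0,
\end{equation}
whose members are analytic in $(y^2,a)$ near the origin. We compare a shot with the singular solution by setting $s=1/y$ and $w(s)=U/U_\infty$. Then
\begin{equation}\label{weq}
(s^2-1)w''-2(\rho-1)sw'+\alpha\gamma(w^p-w)=0,\qquad 1<s<\infty,
\end{equation}
and
\begin{equation}\label{energy}
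E'=\beta s\,w'^2,\qquad E:=\frac12(s^2-1)w'^2+\alpha\gamma\Bigl(\frac{w^{p+1}}{p+1}-\frac{w^2}2\Bigr).
\end{equation}
We rely on two facts, proved for all supercritical $p$ by Dai and Duyckaerts \cite[Sections 2.1 and 2.2]{DD}. First, every shot exists and is positive on $0\le y<1$, and $w$ has a finite limit $c(a)$ as $s\to1$. Second, as $a\to\infty$,
\begin{equation}\label{input}
c(a)\to1,\qquad (w,w')\to(1,0)\quad\text{uniformly on compact subsets of }(1,\infty).
\end{equation}
Since $E$ increases to $0$ as $s\to\infty$, its limit at $s=1$ is negative, and hence $c(a)>0$.

What is known about smoothness at $s=1$ depends on the size of $\rho$, which is the nonzero indicial exponent there.

\paragraph{The range $\rho\le1$.}
This is the range $p\le1+4/(d-3)$; for $d=3$ it contains all supercritical powers. Infinitely many profiles were constructed by Bizo\'n, Maison and Wasserman \cite{BMW} for $d=3$ and odd $p\ge7$, and by Dai and Duyckaerts \cite{DD} in the whole range. For $\rho<1$, Kim \cite{Kim} described the asymptotics of the highly excited profiles.

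\paragraph{The range $\rho>1$.}
Here the only nonconstant profiles that we know of in the literature are explicit. They are
\begin{equation}\label{GS}
U(y)=\frac{2\sqrt{2(d-1)(d-4)}}{d-4+3y^2}\qquad(p=3),
\end{equation}
found by Glogi\'c and Sch\"orkhuber \cite{GS}, and a rational profile for $p=2$, found by Csobo, Glogi\'c and Sch\"orkhuber \cite{CGS}. The computations of Kycia \cite{Ky} suggest that there are infinitely many profiles whenever $p$ is below the Joseph--Lundgren exponent
\[
p_{JL}=\infty\quad(d\le10),\qquad p_{JL}=1+\frac4{d-4-2\sqrt{d-1}}\quad(d\ge11).
\]
This prediction is stated in \cite{DD}, and for $p=2$ in \cite{CGS}. It says nothing about $p\ge p_{JL}$. For the heat equation with the same nonlinearity, nonconstant positive radial profiles are finite in number just above $p_{JL}$ \cite{PQ} and cease to exist above the Lepin exponent $1+6/(d-10)$ \cite{Mi}. We shall see that the wave equation has no analogue of the Lepin exponent.

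\medskip
We measure the failure of smoothness by the amplitude
\begin{equation}\label{B}
B(a)=\lim_{s\to1^+}(s^2-1)^{N-\rho}\,w^{(N)}(s),\qquad N=\lfloor\rho\rfloor+1 .
\end{equation}
Up to a constant factor, this is the coefficient of $(s-1)^\rho$, or of $(s-1)^\rho\log(s-1)$ if $\rho$ is an integer. In \ref{app:endpoint} we show that $B$ is real analytic on $(0,\infty)$ and that a shot is a profile exactly when $B(a)=0$. We prove three statements about its zeros:
\begin{itemize}
\item If $p<p_{JL}$, then $B$ changes sign infinitely often as $a\to\infty$.
\item If $p\ge p_{JL}$, then $B$ has finitely many zeros, except possibly for finitely many $p$ in each dimension.
\item If $\rho>3$, and in particular if $p\ge p_{JL}$, then $B$ has a zero $a_\star>a_0$.
\end{itemize}
The first and third statements together give a nonconstant profile for every supercritical power.

The first statement combines the winding argument of \cite{BMW,DD} with the differentiability of the amplitude. The third is the hardest, because no limiting regime and no explicit nonconstant solution is available. Two of our techniques were used by Bizo\'n \cite{Bi} for the Yang--Mills equation: the light-cone amplitude is evaluated for large $a$ from a hypergeometric solution, and its sign is read off from the tail of a Taylor series at the origin. In \cite{Bi} that series solves the linearization about an explicit profile. High-order Taylor coefficients also govern smoothness at the sonic point in \cite{MRRS}. The new ingredient here is a change of variables in which the full nonlinear recurrence is quadratic and all its convolution terms have the same sign.

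Section~\ref{sec:large} treats large $a$ and proves the first two statements. Section~\ref{sec:positive} proves the third and concludes with the main theorem. The local theory at the light cone and the asymptotics of the Taylor coefficients are in the appendices.

\section{Large-$a$ behavior}\label{sec:large}

The difference $v=1-w$ satisfies
\begin{equation}\label{veq}
(s^2-1)v''-2(\rho-1)sv'+Vv=0,\qquad V=\alpha\gamma\,\frac{w-w^p}{1-w}.
\end{equation}
By \eqref{input}, $V\to2\gamma$ locally uniformly as $a\to\infty$, so the limiting equation is
\begin{equation}\label{linear}
(s^2-1)\phi''-2(\rho-1)s\phi'+2\gamma\phi=0 .
\end{equation}
For large $s$ its solutions behave like $s^k$, where $k(\beta-k)=2\gamma$. Since
\[
\beta^2-8\gamma=(\beta-2)^2-4(d-1),
\]
these exponents are nonreal exactly when $p<p_{JL}$.

We write $B[\phi]$ for the limit \eqref{B} with $\phi$ in place of $w$. Let $Z(a)=(v(2),v'(2))$. This vector is nonzero by uniqueness, and it tends to zero by \eqref{input}. Lemma~\ref{lem:endpoint} shows that the amplitude is an analytic function of the Cauchy data at $s=2$ near the solution $w=1$. It is a locally uniform limit of analytic functions, so it can be differentiated under the limit. Hence
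\begin{equation}\label{Blinear}
B(a)=-B[\phi_a]+O\bigl(|Z(a)|^2\bigr),
\end{equation}
where $\phi_a$ solves \eqref{linear} with Cauchy data $Z(a)$ at $s=2$.

For $\operatorname{Re}k\le\beta/2$, the function
\begin{equation}\label{Phi}
\Phi_k(s)=s^k\,{}_2F_1\Bigl(-\frac k2,\frac{1-k}2;1+\frac\beta2-k;s^{-2}\Bigr)
\end{equation}
solves \eqref{linear} with $2\gamma$ replaced by $k(\beta-k)$. If $k$ is not a nonnegative integer, the series does not terminate, and its radius of convergence is $1$. The hypergeometric equation has no singular point on the unit circle other than $1$, so $\Phi_k$ is not analytic at $s=1$. Lemma~\ref{lem:endpoint} then gives
\begin{equation}\label{BPhi}
B[\Phi_k]\ne0\qquad(k\ne0,1,2,\dots).
\end{equation}

\subsection{The case $p<p_{JL}$}\label{sec:below}

Here $k$ is nonreal, so \eqref{BPhi} shows that $B[\,\cdot\,]$ is a nonzero linear functional on the real solutions of \eqref{linear}. These solutions have infinitely many zeros as $s\to\infty$, and this remains true if $2\gamma$ is decreased slightly. By the Sturm comparison theorem, the number $n(a)$ of zeros of $v$ in $[2,\infty)$ tends to infinity with $a$.

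Let $\theta(s;a)$ be the polar angle of the nonzero vector $(v,sv')$, normalized by $\theta\to0$ as $s\to\infty$. It is continuous in $(1/s,a)$ up to $1/s=0$. At a zero of $v$ we have $\theta'=-1/s<0$. Therefore
\[
\theta(2;a)\ge\pi n(a)-\frac\pi2\longrightarrow\infty .
\]
Thus $Z(a)$ winds infinitely often around the origin while tending to it. In particular, $B[\phi_a]/|Z(a)|$ takes both its positive maximum and its negative minimum at arbitrarily large values of $a$. By \eqref{Blinear}, $B(a)$ changes sign infinitely often.

\subsection{The case $p\ge p_{JL}$}\label{sec:above}

Now the smaller exponent
\begin{equation}\label{kappa}
\kappa=\tfrac12\Bigl(\beta-\sqrt{\beta^2-8\gamma}\Bigr)
\end{equation}
is real, and $0<\kappa<(d-2)/2$. Since $2\gamma=d-2+\beta$, we have $(\kappa-1)\beta=\kappa^2+d-2$. Hence, for fixed $d$, the exponent $\kappa$ determines $p$, and it is an integer for only finitely many $p$. We assume in this subsection that it is not an integer.

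Put $F=\Phi_\kappa$ and choose $s_1\ge2$ so that $F>0$ on $[s_1,\infty)$. The weighted Wronskian
\[
W=(s^2-1)^{1-\rho}(v'F-vF')
\]
is $O(s^{\kappa-\beta})$ at infinity. By the convexity of $w^p$,
\[
W'=\alpha\gamma(s^2-1)^{-\rho}\bigl(w^p-1-p(w-1)\bigr)F\ge0\qquad(s\ge s_1).
\]
Thus $W\le0$ there. The quotient $v/F$ is therefore nonincreasing, and it tends to zero at infinity, so
\begin{equation}\label{barrier}
0\le v(s)\le\frac{v(s_1)}{F(s_1)}F(s)\qquad(s\ge s_1).
\end{equation}
By \eqref{veq}, every sequence $a\to\infty$ has a subsequence along which $v/|Z(a)|$ converges in $C^1_{\rm loc}(1,\infty)$ to a nonzero solution $\phi$ of \eqref{linear}. By \eqref{barrier}, $\phi=O(s^\kappa)$. A solution independent of $F$ grows like $s^{\beta-\kappa}$, or like $s^\kappa\log s$ if $p=p_{JL}$. Hence $\phi=CF$ with $C\ne0$, and along the subsequence
\[
\frac{B(a)}{|Z(a)|}\longrightarrow-C\,B[F]\ne0 .
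\]
It follows that $B(a)\ne0$ for all large $a$.

The zeros cannot accumulate at $a=0$ either. The function $\tilde w=y^\alpha U/a$ is a constant multiple of $w$. It solves \eqref{weq} with the last term replaced by $\lambda\tilde w^p-\alpha\gamma\tilde w$, where $\lambda=a^{p-1}$. As $\lambda\to0$, its Cauchy data at $s=2$ converge to those of the positive solution $\Phi_{-\alpha}$. Lemma~\ref{lem:endpoint} and \eqref{BPhi} give $B[\tilde w]\to B[\Phi_{-\alpha}]\ne0$. Being real analytic, $B$ therefore has finitely many zeros.

\section{A profile from positive Taylor coefficients}\label{sec:positive}

Throughout this section we assume that
\[
\rho>3,\qquad\text{that is,}\qquad\beta>5 .
\]
This holds if $p\ge p_{JL}$, since then $\beta^2\ge8\gamma>8\beta$.

\subsection{Hodograph variables}

We introduce
\begin{equation}\label{hodograph}
z=w^{p-1}=\frac{y^2U^{p-1}}{\alpha\gamma},\qquad
q=-\frac{yU'}{\alpha U},\qquad
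m=1-q=-\frac{sw'}{\alpha w},\qquad
e=(1-y^2)m^2 .
\end{equation}
Since $y\,dz/dy=2mz$, we can use $z$ as the independent variable as long as $m>0$. We call a shot \emph{monotone} if $m>0$ on the closed interval $0\le y\le1$, and we denote by $z_1=c(a)^{p-1}$ and $m_1$ the values of $z$ and $m$ at $y=1$. By Lemma~\ref{lem:endpoint}, $m$ is jointly continuous in $(y,a)$ up to $y=1$, so monotonicity is an open condition on $a$.

Let $D=z\,d/dz$. Then
\begin{align}
De&=\gamma(1-z)-\beta m-\alpha e,\label{sys1}\\
2e\,Dm&=m\,De+m^2-e.\label{sys2}
\end{align}
To obtain \eqref{sys1}, note that $(s^2-1)w'^2=\alpha^2w^2e$ and $w\,d/dw=(2/\alpha)D$, and write \eqref{energy} as $dE/dw=-\alpha\beta mw$. Equation \eqref{sys2} follows by inserting $y^2=1-e/m^2$ into $mD(y^2)=y^2$.

\subsection{The recurrence}

Near the origin every shot has convergent expansions
\[
q=\sum_{n\ge1}q_nz^n,\qquad e=1+\sum_{n\ge1}e_nz^n .
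\]
From \eqref{origin} and \eqref{hodograph},
\begin{equation}\label{first}
b:=q_1=\frac\gamma d\Bigl(1-\Bigl(\frac{a_0}a\Bigr)^{p-1}\Bigr),\qquad e_1=-2b-\alpha\gamma a^{1-p}.
\end{equation}
Equation \eqref{sys1} is linear and gives
\begin{equation}\label{en}
e_n=\frac{\beta}{n+\alpha}\,q_n\qquad(n\ge2),
\end{equation}
while the coefficient of $z^n$ in \eqref{sys2} gives
\[
(n-1)(2q_n+e_n)+\sum_{\substack{i+j=n\\ i,j\ge1}}\bigl[(2j-i)e_iq_j+q_iq_j\bigr]=0 .
\]
We insert \eqref{en}, separate the terms with $i=1$ or $j=1$, and symmetrize the others. The result is $q_n=b\,h_n$, where $h_1=1$,
\begin{equation}\label{h2}
A_2h_2=b+\alpha\gamma a^{1-p},
\end{equation}
and
\begin{equation}\label{rec}
A_nh_n=L_nh_{n-1}-b\sum_{\substack{i+j=n\\ i,j\ge2}}C_{ij}h_ih_j\qquad(n\ge3).
\end{equation}
Here
\[
A_n=(n-1)\Bigl(2+\frac\beta{n+\alpha}\Bigr),\qquad
L_n=-(2n-3)e_1-2b+\frac{(n-3)\beta b}{n-1+\alpha},
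\]
and
\begin{equation}\label{Cij}
C_{ij}=1+\frac\beta2\Bigl(\frac{2j-i}{i+\alpha}+\frac{2i-j}{j+\alpha}\Bigr)
=1+\frac\beta2\,\frac{2(i^2-ij+j^2)+\alpha(i+j)}{(i+\alpha)(j+\alpha)}>0 .
\end{equation}
The positivity of $C_{ij}$ is the reason for choosing the variables \eqref{hodograph}.

We consider the set
\[
\mathcal P=\{a\ge a_0:\ \text{the shot is monotone and }h_n(a)\ge0\text{ for all }n\}.
\]
For the constant solution we have $m=1$, $b=0$ and $e_1=-1/z_1$. The recurrence then reduces to
\[
\frac{z_1h_n}{h_{n-1}}=\frac{(n-\frac32)(n+\alpha)}{(n-1)(n+\alpha+\frac\beta2)}=1-\frac\rho n+O(n^{-2})\qquad(n\ge2).
\]
All these ratios are positive. Hence $a_0\in\mathcal P$, and
\begin{equation}\label{start}
\lim_{n\to\infty}n^\rho z_1^nh_n\in(0,\infty)\qquad\text{at }a=a_0 .
\end{equation}

\begin{lemma}\label{lem:strict}
If $a\in\mathcal P$, then $h_n(a)>0$ for every $n$.
\end{lemma}

\begin{proof}
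We have just checked this for $a=a_0$. For $a>a_0$ we have $b>0$, so $h_2>0$ by \eqref{h2}. Suppose that $h_n$, with $n\ge3$, is the first coefficient that vanishes. In \eqref{rec} at order $n+1$ the term $L_{n+1}h_n$ drops out, and the sum is nonempty with positive terms. Thus $h_{n+1}<0$, which contradicts $a\in\mathcal P$.
\end{proof}

\subsection{Compactness}

Let $a\in\mathcal P$. The function $q$ is real analytic on $[0,z_1)$ and has nonnegative Taylor coefficients. By Pringsheim's theorem its series converges for $|z|<z_1$, and monotone convergence gives
\begin{equation}\label{sum}
\sum_{n\ge1}q_nz_1^n=1-m_1 .
\end{equation}
In particular, $m\ge m_1$ and $D^2m\le0$ on $[0,z_1)$.

We next compute the derivatives of $m$ at the light cone. Since $\rho>3$, Lemma~\ref{lem:endpoint} shows that $m\in C^2[0,z_1]$ and $eD^3m\to0$ as $z\to z_1$. By \eqref{sys1}, $e\in C^3[0,z_1]$. Evaluating \eqref{sys2} and its first two $D$-derivatives at $z_1$, where $e=0$ and $m\ne0$, we find successively
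\begin{equation}\label{cone0}
De=-m,\qquad D^2e=-3Dm-1,\qquad m\bigl(D^3e+5D^2m\bigr)=-(2Dm+1)(Dm+1).
\end{equation}
Together with \eqref{sys1} and its first two derivatives, this gives, at $z=z_1$,
\begin{align}
(\beta-1)m&=\gamma(1-z),\label{cone1}\\
(\beta-3)Dm&=(\gamma-1)(m-1),\label{cone2}\\
(\beta-5)mD^2m&=(2Dm+1)(Dm+1)+m\bigl(\alpha(3Dm+1)-\gamma z\bigr).\label{cone3}
\end{align}

\begin{lemma}\label{lem:compact}
The set $\mathcal P$ is compact.
\end{lemma}

\begin{proof}
Suppose that $m_1\to0$ along a sequence in $\mathcal P$. By \eqref{cone1} and \eqref{cone2}, $z_1\to1$ and
\[
Dm(z_1)\to-\chi,\qquad\chi=\frac{\gamma-1}{\beta-3}>1 .
\]
The right-hand side of \eqref{cone3} then tends to $(2\chi-1)(\chi-1)>0$, whereas the left-hand side is nonpositive. This is impossible, so there is $\mu>0$ such that $m_1\ge\mu$ on $\mathcal P$.

By \eqref{cone1}, $z_1\le1-(\beta-1)\mu/\gamma$ on $\mathcal P$. Since $z_1\to1$ as $a\to\infty$ by \eqref{input}, the set $\mathcal P$ is bounded. It is closed because the inequalities $h_n\ge0$ and $m\ge\mu$ pass to the limit.
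\end{proof}

\subsection{The last positive shot}

By Lemma~\ref{lem:strict}, no single coefficient can vanish at a point of $\mathcal P$. Positivity can therefore be lost only in the tail of the series. The next result, proved in \ref{app:tail}, shows that the tail is controlled by the amplitude.

\begin{proposition}\label{prop:tail}
Every point of $\mathcal P$ has a complex neighborhood on which $z_1$, $B$ and all the $q_n$ are holomorphic in $a$, and on which
\[
n^\rho z_1(a)^nq_n(a)\longrightarrow K(a)B(a)
\]
uniformly, with $K$ holomorphic and nowhere zero.
\end{proposition}

It follows that, near each point of $\mathcal P$,
\begin{equation}\label{H}
n^\rho z_1^nh_n\longrightarrow H:=\frac{KB}b\qquad\text{uniformly}.
\end{equation}
This is immediate at points other than $a_0$. At $a_0$, where $b$ vanishes, the convergence is uniform on a small circle centered at $a_0$. The functions $h_n$ are holomorphic, so the maximum principle extends the convergence to the disc and defines $H$ there.

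Suppose that $a\in\mathcal P$ and $H(a)\ne0$. Then $H(a)>0$. By \eqref{H}, there is $n_0$ such that the coefficients $h_n$ with $n\ge n_0$ are all positive on one real neighborhood of $a$. By Lemma~\ref{lem:strict}, the remaining finitely many coefficients are also positive near $a$, and nearby shots are monotone. We have shown that
\begin{equation}\label{open}
a\in\mathcal P,\quad H(a)\ne0\quad\Longrightarrow\quad[a,a+\delta)\subset\mathcal P\ \text{ for some }\delta>0 .
\end{equation}

We can now state the main result.

\begin{theorem}\label{main}
For every $d\ge3$ and every $p>(d+2)/(d-2)$, equation \eqref{profile} has a nonconstant profile that is positive and analytic on $[0,1]$. More precisely:
\begin{enumerate}
\item[(a)] If $p<p_{JL}$, there are infinitely many such profiles.
\item[(b)] If $d\ge8$ and $p>(d-3)/(d-7)$, and in particular if $p\ge p_{JL}$, there is such a profile $U_\star$ with
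\[
U_\star'(y)<0,\qquad U_\star(y)<U_\infty(y)\qquad(0<y\le1).
\]
\item[(c)] If $p\ge p_{JL}$ and the number $\kappa$ in \eqref{kappa} is not an integer, there are only finitely many profiles.
\end{enumerate}
\end{theorem}

\begin{proof}
All shots are positive. By Lemma~\ref{lem:endpoint}, the profiles correspond to the zeros of $B$, and they are analytic. Parts (a) and (c) thus follow from Sections~\ref{sec:below} and~\ref{sec:above}.

The hypothesis of (b) is equivalent to $\rho>3$. By Lemma~\ref{lem:compact}, we can define
\[
a_\star=\max\mathcal P .
\]
By \eqref{start}, $H(a_0)>0$, so \eqref{open} gives $a_\star>a_0$. Since $a_\star$ is the maximum, \eqref{open} also forces $H(a_\star)=0$. Hence $B(a_\star)=0$, and $U_\star=U(\,\cdot\,;a_\star)$ is a profile. As $b>0$, we have $q>0$ for $0<y\le1$, which means $U_\star'<0$. Finally, $z\le z_1<1$ by monotonicity and \eqref{cone1}, which means $U_\star<U_\infty$.

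Parts (a) and (b) together cover all supercritical powers.
\end{proof}

\begin{remark}
Part (a) gives infinitely many profiles of the cubic equation for $5\le d\le12$ and of the quadratic equation for $7\le d\le15$. Only the lowest dimension in each list is covered by \cite{DD}.
\end{remark}

\begin{remark}
For the explicit cubic profile \eqref{GS} with $d\ge10$ one finds
\[
m=\sqrt{1-2bz},\qquad b=\frac{3(d-3)}{4(d-1)} .
\]
Its coefficients $q_n$ are positive, so this profile belongs to $\mathcal P$. It is the numerically observed threshold solution of \cite{GMS}, at least in the dimensions studied there, and it is natural to ask whether $U_\star$ plays the same role for general $p$. We prove nothing here about stability. We also leave open the finiteness of the set of profiles for the finitely many powers at which $\kappa$ is an integer; existence at these powers is included in (b).
\end{remark}

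\appendix
\renewcommand{\thesection}{Appendix~\Alph{section}}
\renewcommand{\thesubsection}{\Alph{section}.\arabic{subsection}}
\renewcommand{\theequation}{\Alph{section}.\arabic{equation}}
\renewcommand{\thetheorem}{\Alph{section}.\arabic{theorem}}

\section{The amplitude at the light cone}\label{app:endpoint}

We treat integer and noninteger values of $\rho>\frac12$ together. Consider
\begin{equation}\label{general}
(s^2-1)w''-2(\rho-1)sw'+f(w)=0,
\end{equation}
where $f$ is holomorphic on an open set $O\subset\mathbb C$ and may depend holomorphically on a parameter. By the \emph{data} we mean $w(2)$, $w'(2)$ and this parameter. We write
\[
\sigma=s-1,\qquad\eta=\frac{N-\rho}2\in\Bigl(0,\frac12\Bigr],\qquad
S_\delta=\{0<|\sigma|<\delta,\ |\arg\sigma|<\pi\}.
\]

\begin{lemma}\label{lem:endpoint}
Let $w_*$ be a solution of \eqref{general} on $(1,2]$ with values in a compact subset of $O$. There is $\delta>0$ such that, for all complex data close to those of $w_*$, the solution $w$ exists on $(1,2]$ and extends holomorphically to $S_\delta$. The following statements hold, uniformly in $S_\delta$ and in the data.
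\begin{enumerate}
\item[(i)] For $j<\rho$, the derivative $w^{(j)}$ is bounded and has a limit as $\sigma\to0$, and $\sigma w^{(j+1)}\to0$. If $\rho$ is an integer, then $w^{(\rho)}=O(|\log|\sigma||)$.
\item[(ii)] There is a number $B[w]$ such that $(s^2-1)^{N-\rho}w^{(N)}=B[w]+O(|\sigma|^\eta)$.
\item[(iii)] The limits in (i) and the number $B[w]$ are holomorphic functions of the data.
\end{enumerate}
Moreover, $w$ is smooth up to $s=1$ if and only if $B[w]=0$, and it is then analytic at $s=1$.
\end{lemma}

The lemma applies to every shot, with $O=\{\operatorname{Re}w>0\}$, because $c(a)>0$. It also applies to the linear equations of Section~\ref{sec:large}, whose solutions are bounded near $s=1$ because the indicial exponents are $0$ and $\rho$.

\begin{proof}
Differentiating \eqref{general} $n$ times gives
\begin{equation}\label{ladder}
\Bigl((s^2-1)^{n+1-\rho}w^{(n+1)}\Bigr)'=-(s^2-1)^{n-\rho}R_n,\qquad
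R_n=n(n-\beta)w^{(n)}+\bigl(f(w)\bigr)^{(n)} .
\end{equation}
We integrate these identities along the path that runs on the real axis from $2$ to $1+|\sigma|$ and then on a circular arc about $1$ to $1+\sigma$.

\emph{Existence.} Fix a compact neighborhood $M\subset O$ of the closure of the range of $w_*$. As long as $w$ stays in $M$, the function $R_0$ is bounded. Since $\rho>\frac12$, identity \eqref{ladder} with $n=0$ gives $|w'|\le C|\sigma|^{-1/2}$, with $C$ independent of $\delta\le\frac12$. Thus $w$ varies by $O(\sqrt\delta)$ within $S_\delta$. We first choose $\delta$ small, and then restrict the data so that $w$ is close to $w_*$ on $[1+\delta,2]$. Then $w$ never reaches the boundary of $M$. It therefore exists in $S_\delta$ and is holomorphic in $s$ and in the data.

\emph{Bounds on the derivatives.} Suppose that $w,\dots,w^{(n)}$ are bounded. Then so is $R_n$, and \eqref{ladder} shows that $w^{(n+1)}$ is bounded if $n+1<\rho$, and is $O(|\log|\sigma||)$ if $n+1=\rho$. By induction we obtain the bounds in (i). For $n\ge1$, $R_n$ is affine in $w^{(n)}$, so in all cases $R_{N-1}=O(|\log|\sigma||)$. Since $N-1-\rho>-1$, the right-hand side of \eqref{ladder} with $n=N-1$ is integrable up to $s=1$. Hence
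\begin{equation}\label{Bint}
(s^2-1)^{N-\rho}w^{(N)}(s)=B[w]-\int_1^s(t^2-1)^{N-1-\rho}R_{N-1}\,dt
\end{equation}
for a constant $B[w]$, which proves (ii). For $j<\rho$ we now have $w^{(j+1)}=O(|\sigma|^{-\nu})$ for some $\nu<1$, and this gives the rest of (i). All the limits are uniform in the data, so (iii) follows.

\emph{Smoothness.} If $w$ is smooth up to $s=1$, then $B[w]=0$ because $N>\rho$. Conversely, let $B[w]=0$. Then \eqref{Bint} reads $w^{(N)}=\mathcal TR_{N-1}$, where
\[
\mathcal Tg(s)=-(s^2-1)^{\rho-N}\int_1^s(t^2-1)^{N-1-\rho}g(t)\,dt .
\]
In particular $w^{(N)}=O(|\log|\sigma||)$, so $Y=(w,\dots,w^{(N-1)})$ is continuous at $s=1$. It solves
\[
Y(s)=Y(1)+\int_1^s\bigl(Y_1,\dots,Y_{N-1},\mathcal TR_{N-1}(Y)\bigr)\,dt,
\]
where $Y_j=w^{(j)}$ and $R_{N-1}$ is a holomorphic function of $Y$. The operator $\mathcal T$ is bounded in the supremum norm, uniformly for small $\delta$, both on $C[1,1+\delta]$ and on the bounded holomorphic functions in the disc $|\sigma|<\delta$. For small $\delta$ the integral equation is therefore a contraction near the constant $Y(1)$ in both spaces. By uniqueness, $Y$ is the restriction of the holomorphic fixed point.
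\end{proof}

\section{Asymptotics of the Taylor coefficients}\label{app:tail}

We prove Proposition~\ref{prop:tail}. Fix $\bar a\in\mathcal P$ and let $a$ range over a small complex neighborhood of $\bar a$. By Lemma~\ref{lem:endpoint}, the functions $c$, $z_1$, $m_1$ and $B$ are holomorphic there. The first three are nonzero and have small arguments. We use the variable
\[
\xi=\frac z{z_1(a)},
\]
which places the light cone at $\xi=1$ for every $a$. All estimates below are uniform in $a$.

\paragraph{Near the light cone.}
Since $w''$ is bounded in $S_\delta$ and $s\,dz/ds=-2mz$, we have
\[
\frac{d\xi}{ds}=-2m_1+O(\sigma),\qquad1-\xi=2m_1\sigma\bigl(1+O(\sigma)\bigr).
\]
The map $\log\sigma\mapsto\log(1-\xi)$ is defined on a half-strip, and its derivative is $1+O(\sigma)$. For small $\delta$ it is therefore univalent. Moreover, the image of $S_\delta$ in the $\xi$-plane contains a sector
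\[
\Sigma=\bigl\{0<|1-\xi|<2\delta_1,\ |\arg(1-\xi)|<\tfrac{3\pi}4\bigr\}
\]
independent of $a$. Thus $q=1+sw'/(\alpha w)$ is a holomorphic function of $\xi\in\Sigma$.

By the chain rule, $d^{N-1}q/d\xi^{N-1}$ equals
\[
\frac s{\alpha w}\Bigl(\frac{d\xi}{ds}\Bigr)^{1-N}w^{(N)}
\]
plus a polynomial in $w',\dots,w^{(N-1)}$ with bounded coefficients. Lemma~\ref{lem:endpoint} gives
\begin{equation}\label{local}
\frac{d^{N-1}q}{d\xi^{N-1}}=K_0(a)B(a)(1-\xi)^{-2\eta}+O\bigl(|1-\xi|^{-\eta}\bigr)\qquad(\xi\in\Sigma),
\end{equation}
where
\[
K_0=\frac{m_1^{2\eta}(-2m_1)^{1-N}}{\alpha c}\ne0 .
\]

\paragraph{The rest of the unit circle.}
Let first $a=\bar a$. By \eqref{sum} and \eqref{en}, the series for $m$ and $e$ converge absolutely on $|\xi|\le1$, and $e_n\ge0$ for $n\ge2$. Since $e$ vanishes at $\xi=1$,
\[
\frac e{1-\xi}=1-\sum_{n\ge1}t_n\xi^n,\qquad t_n=\sum_{j>n}e_jz_1^j\ge0 .
\]
As $\xi\to1^-$, the left-hand side tends to $-De(z_1)=m_1$, by \eqref{cone0}. Hence $\sum t_n=1-m_1$, and
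\begin{equation}\label{nonzero}
|e|\ge m_1|1-\xi|\qquad(|\xi|\le1).
\end{equation}
The system \eqref{sys1}--\eqref{sys2} is regular wherever $ze\ne0$. By \eqref{nonzero}, its solution $(m,e)$, which is continuous on the closed disc, extends holomorphically across every point of the unit circle other than $1$. For small $\varepsilon>0$ it is therefore holomorphic, with $e\ne0$, in a neighborhood of the simply connected compact set
\[
\Omega=\{|\xi|\le1+\varepsilon,\ |1-\xi|\ge\delta_1\}.
\]

For $a$ near $\bar a$, the solution is holomorphic in $(\xi,a)$ on a fixed disc about $\xi=0$. By analytic dependence on initial values and parameters, it extends to a neighborhood of $\Omega$, with uniform bounds, once the neighborhood of $\bar a$ is small enough.

If $\varepsilon$ is small compared with $\delta_1$, the set $\Omega\cap\Sigma$ is connected and contains a real interval. For real $a$ the shot is monotone, and the two definitions of $q$ both describe it on this interval. By the identity theorem they agree on $\Omega\cap\Sigma$ for all $a$. Consequently $q$ is holomorphic in
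\[
\Delta=\bigl\{|\xi|<1+\varepsilon,\ \xi\ne1,\ |\arg(1-\xi)|<\tfrac{3\pi}4\bigr\},
\]
and \eqref{local} holds throughout $\Delta$.

\paragraph{Passage to the coefficients.}
We use the transfer theorem of Flajolet and Odlyzko \cite{FO}. If $g$ is holomorphic in $\Delta$ and $|g|\le C|1-\xi|^{-\eta}$ there, then its $n$th Taylor coefficient is at most $C'Cn^{\eta-1}$ in modulus, where $C'$ depends only on $\Delta$ and $\eta$. The $n$th Taylor coefficient of $(1-\xi)^{-2\eta}$ is $n^{2\eta-1}(1+O(1/n))/\Gamma(2\eta)$. Comparing the coefficients of $\xi^{n-N+1}$ in \eqref{local}, we obtain
\[
\frac{n!}{(n-N+1)!}\,z_1^nq_n=\frac{K_0B}{\Gamma(2\eta)}\,n^{2\eta-1}+O(n^{\eta-1}).
\]
Since $N-2\eta=\rho$, this says that
\[
n^\rho z_1^nq_n=\frac{K_0B}{\Gamma(2\eta)}+O(n^{-\eta}),
\]
uniformly in $a$. This proves Proposition~\ref{prop:tail} with $K=K_0/\Gamma(2\eta)$.

\end{document}
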